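\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\refl}{\mathcal{R}}
\DeclareMathOperator{\pIm}{Im}
\DeclareMathOperator{\pRe}{Re}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\Area}{Area}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Constant mean curvature annuli in $\h^2\times\R$]{Tilted Delaunay surfaces and the classification of embedded constant mean curvature annuli in $\h^2\times\R$}
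\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10; Secondary 53C30}
\keywords{Constant mean curvature, product spaces, unduloids, annular ends, Abresch--Rosenberg differential, Jacobi functions}

\begin{document}

\begin{abstract}
We classify the properly embedded annuli with constant mean curvature $H>\frac12$ in $\h^2\times\R$. They form an explicit $2$-parameter family of singly periodic surfaces, in which every geodesic is the axis of a $1$-parameter family of unduloids. This proves the existence of tilted unduloids, conjectured by Vr\v{z}ina, and settles for embedded surfaces a uniqueness conjecture of Meeks. We also prove that every properly embedded annular end with $H>\frac12$ converges exponentially to one of these unduloids. No cylindrical boundedness, symmetry or curvature bound is assumed.
\end{abstract}

\maketitle

\section{Introduction}

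Delaunay's unduloids govern the behaviour at infinity of the properly embedded surfaces of $\R^3$ with finite topology and constant mean curvature $H>0$ ($H$-surfaces, for short). Meeks~\cite{Meeks} proved that each end of such a surface is \emph{cylindrically bounded}, that is, it stays within bounded distance of a geodesic. Korevaar, Kusner and Solomon~\cite{KKS} then showed that each end converges exponentially to an unduloid, and that there are no other properly embedded $H$-annuli. The same holds in $\h^3$ for $H>1$, see~\cite{KKMS}. The proofs rely on the abundance of mirror symmetries in space forms, and their outcome is rotational symmetry.

In $\h^2\times\R$ the corresponding range is $H>\frac12$, where $H$-spheres exist. The only mirrors are now vertical planes and horizontal slices, and only vertical geodesics are axes of continuous groups of rotations. Three $1$-parameter families of properly embedded $H$-annuli have been found: the rotational unduloids~\cite{HH,PR}, the cylinders invariant under translations along a geodesic of any slope~\cite{Onnis}, and the horizontal unduloids of Manzano and Torralbo~\cite{MT14,MT}. The last ones come from a conjugate Plateau construction and have no continuous symmetry. Vr\v{z}ina~\cite{Vrzina} conjectured that every tilted geodesic is also the axis of a $1$-parameter family of unduloids, and reduced the existence of such surfaces to a uniqueness problem in Berger spheres. Our first result produces all of them.

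\begin{theorem}\label{thm:existence}
For each $H>\frac12$ there is a continuous family $\Sigma_{\lambda,\vartheta}$, with $\lambda\geq0$ and $\vartheta\in[0,\frac\pi2]$, of pairwise non-congruent properly embedded $H$-annuli in $\h^2\times\R$. The surface $\Sigma_{\lambda,\vartheta}$ is invariant, with compact quotient, under a translation along a geodesic making angle $\vartheta$ with the vertical. It is a symmetric bigraph over a strip in a vertical plane containing this geodesic. Moreover:
\begin{enumerate}[label=(\roman*)]
\item it is invariant under all translations along the geodesic if and only if $\lambda=0$;
\item it is rotational if and only if $\vartheta=0$.
\end{enumerate}
\end{theorem}

We call all these surfaces \emph{unduloids}. Their fundamental forms are given by elliptic functions, and they degenerate into chains of spheres as $\lambda\to\infty$ (Remark~\ref{rmk:spheres}).

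As recorded in~\cite{Vrzina}, Meeks conjectured that every properly embedded $H$-annulus with $H>\frac12$ is an unduloid, see~\cite[Conjecture~4.22(2)]{MP}. It is known that there are no properly embedded $H$-surfaces with finite topology and one end~\cite{NR,EGR}. For surfaces of finite topology at bounded distance from a \emph{vertical} geodesic, Mazet~\cite{Mazet} proved rotational symmetry, using estimates that go back to Hoffman, de Lira and Rosenberg~\cite{HLR}. We prove the conjecture with no additional hypothesis.

\begin{theorem}\label{thm:uniqueness}
Every properly embedded $H$-annulus in $\h^2\times\R$ with $H>\frac12$ is congruent to exactly one of the surfaces $\Sigma_{\lambda,\vartheta}$.
\end{theorem}

The three known families therefore lie on the three edges of the moduli space $[0,\infty)\times[0,\frac\pi2]$. In particular, the horizontal unduloids of~\cite{MT14,MT} become explicit. The same family describes all annular ends.

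\begin{theorem}\label{thm:ends}
Let $E\subset\h^2\times\R$ be a properly embedded $H$-surface diffeomorphic to $\mathbb S^1\times[0,\infty)$, with $H>\frac12$. Outside a compact set, $E$ is the normal graph over an end of an unduloid of a function that decays exponentially with all its derivatives.
\end{theorem}

Hence a properly embedded $H$-surface with finite topology and $H>\frac12$ has bounded curvature and linear area growth, and all its ends are cylindrically bounded. For an end at bounded distance from a vertical geodesic, subsequential convergence of its translates to a rotational unduloid was obtained in~\cite{Mazet}. We do not treat Alexandrov-embedded surfaces, nor do we decide whether a surface with two ends can have positive genus.

The proof of Theorem~\ref{thm:uniqueness} needs a substitute for rotational symmetry. In Section~\ref{sec:jacobi} we use the Abresch--Rosenberg differential~\cite{AR} to define a Jacobi function $G$, which plays the role of Shiffman's function for minimal surfaces~\cite{Shiffman,Hauswirth}. The equation $G=0$ is solved in Section~\ref{sec:construction} by separation of variables, in the spirit of Abresch~\cite{Abresch}, and its solutions are the unduloids. Section~\ref{sec:ends} provides area and curvature estimates for an arbitrary annular end. In the absence of tilted mirrors we cannot place the end in a cylinder at that stage, and we confine it to a neighbourhood of a monotone curve instead. In Section~\ref{sec:classification} we find one plane of symmetry and deduce that $G$ vanishes. Section~\ref{sec:asymptotics} contains the proof of Theorem~\ref{thm:ends}.

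\section{A Jacobi function of Shiffman type}\label{sec:jacobi}

We fix $H>\frac12$ and write $\eps=\frac1{2H}\in(0,1)$. Let $\Pi$ and $t$ be the projections of $\h^2\times\R$ onto its factors, and let $\xi=\partial_t$. A \emph{plane} is a horizontal slice or a vertical plane $P=\Gamma\times\R$, where $\Gamma$ is a geodesic of $\h^2$. A \emph{half-space} is a component of the complement of a plane. In Fermi coordinates $(r,s,t)$ about $P=\{r=0\}$ the metric reads
\[\df r^2+\cosh^2r\,\df s^2+\df t^2.\]
The map $\Phi=(s,t)$ onto $\R^2\equiv P$ does not increase distances, and translations in $(s,t)$ are isometries.

\subsection{The structure equations}
Let $X:\Sigma\to\h^2\times\R$ be an $H$-immersion with unit normal $N$ and shape operator $S=-\overline\nabla N$, so that $\operatorname{tr}S=2H$. Write $h=t\circ X$ and $\xi=T+\nu N$ with $T$ tangent. Then
\begin{equation}\label{eqn:daniel}
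\begin{gathered}
K=\det S-\nu^2,\qquad \Div S=-\nu T,\\
\nabla T=\nu S,\qquad\nabla\nu=-ST,\qquad |T|^2+\nu^2=1,
\end{gathered}
\end{equation}
where the second identity is the Codazzi equation for constant trace. Conversely, any such data on a simply connected surface come from an immersion, which is unique up to isometries~\cite{Daniel}. If $\nabla T=\nu S$, the traceless part of $S+\eps T\otimes T$ has divergence $\Div S+\nu T$. Thus the Codazzi equation says that the Abresch--Rosenberg differential
\[Q=4\bigl(2H\langle S\partial_z,\partial_z\rangle+h_z^2\bigr)\df z^2\]
is holomorphic.

Assume that $z=x+iy$ is a conformal parameter in which $Q=-\df z^2$. Write the metric as $\rho^2|\df z|^2$ with $\rho=e^w$, and set $e_1=\partial_x/\rho$, $e_2=\partial_y/\rho$ and $T=ue_1+be_2$. The operator $S+\eps T\otimes T$ is diagonal in this frame, so we can define $\alpha$ and $\beta$ by
\begin{equation}\label{eqn:shape}
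S=\rho^{-1}\operatorname{diag}(\alpha,\beta)+\eps\bigl((1-\nu^2)\,\mathrm{id}-T\otimes T\bigr).
\end{equation}
The conditions $Q=-\df z^2$ and $\operatorname{tr}S=2H$ become
\begin{equation}\label{eqn:rho}
\rho(\beta-\alpha)=\eps,\qquad \eps(\alpha+\beta)=\rho(1-\eps^2+\eps^2\nu^2),
\end{equation}
and we have the constraints
\begin{equation}\label{eqn:constraints}
u^2+b^2+\nu^2=1,\qquad\beta=(\alpha^2+1-\eps^2+\eps^2\nu^2)^{1/2}.
\end{equation}
Finally, we introduce the functions
\[F=w_x-\eps\nu h_x,\qquad G=w_y-\eps\nu h_y.\]

\begin{lemma}\label{lem:system}
These functions satisfy
\begin{equation}\label{eqn:system}
\begin{aligned}
u_x&=\alpha\nu-bG,& u_y&=bF,\\
b_x&=uG,& b_y&=\beta\nu-uF,\\
\nu_x&=-\alpha u,&\nu_y&=-\beta b,\\
\alpha_x&=\beta F+\eps^2\nu u,\qquad&\alpha_y&=\beta G,\\
\beta_x&=\alpha F,&\beta_y&=\alpha G-\eps^2\nu b,\\
F_x&=-\alpha\beta-G_y,&F_y&=\eps^2ub+G_x.
\end{aligned}
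\end{equation}
Conversely, each solution of~\eqref{eqn:constraints} and~\eqref{eqn:system} on $\R^2$ comes from an $H$-immersion with $Q=-\df z^2$, unique up to isometries.
\end{lemma}

\begin{proof}
We have $\nabla_{\partial_x}e_1=-w_ye_2$, $\nabla_{\partial_y}e_1=w_xe_2$, $h_x=\rho u$ and $h_y=\rho b$. The first three rows are therefore the equations for $\nabla T$ and $\nabla\nu$ in~\eqref{eqn:daniel}. Differentiating~\eqref{eqn:rho} gives
\[(\beta\pm\alpha)_x=\pm F(\beta\pm\alpha)\pm\eps^2\nu u,\qquad(\beta\pm\alpha)_y=\pm G(\beta\pm\alpha)-\eps^2\nu b,\]
which are the next two rows. The Gauss equation and the trace of $\nabla T=\nu S$ read
\[w_{xx}+w_{yy}=-\alpha\beta-\eps\rho(\alpha u^2+\beta b^2)+\rho^2\nu^2,\qquad\eps(h_{xx}+h_{yy})=\rho^2\nu.\]
Hence $F_x+G_y=-\alpha\beta$. Also $F_y-G_x=\eps(\nu_xh_y-\nu_yh_x)=\eps^2ub$.

For the converse, define $\rho=\eps/(\beta-\alpha)$ and define $S$ by~\eqref{eqn:shape}. The equations for $\beta-\alpha$ give $w_x=F+\eps\rho\nu u$ and $w_y=G+\eps\rho\nu b$. The same computations then yield~\eqref{eqn:daniel}, where the Codazzi equation holds because $Q=-\df z^2$ is holomorphic.
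\end{proof}

A \emph{Jacobi function} is a solution of $\Delta\psi+(|S|^2+\operatorname{Ric}(N))\psi=0$. The normal component of any Killing field is an example.

\begin{corollary}\label{cor:jacobi}
$G$ is a Jacobi function.
\end{corollary}

\begin{proof}
Since $\operatorname{Ric}(N)=\nu^2-1$, equations~\eqref{eqn:shape} and~\eqref{eqn:rho} give
\[\rho^2(|S|^2+\operatorname{Ric}(N))=\alpha^2+\beta^2+\eps^2(u^2-b^2).\]
On the other hand, \eqref{eqn:system} gives
\[G_{xx}+G_{yy}=-\eps^2(ub)_x-(\alpha\beta)_y=-\bigl(\alpha^2+\beta^2+\eps^2(u^2-b^2)\bigr)G.\qedhere\]
\end{proof}

\subsection{Flux}
Orient $\Sigma$ so that a positive tangent frame followed by $N$ is positive. Given a Killing field $Y$, choose a $1$-form $\eta_Y$ with $\df\eta_Y=\iota_Y\mathrm{vol}$. As $\Div Y^\top=2H\langle Y,N\rangle$, the usual flux~\cite{KKS,HLR}
\[\Flux(Y)=\int_\gamma\bigl(\iota_{Y^\top}\df A-2H\eta_Y\bigr)\]
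depends only on the homology class of the closed curve $\gamma\subset\Sigma$. Given $o\in\h^2$, let $Y_1,Y_2$ generate the unit-speed translations along two orthogonal geodesics through $o$, and let $Y_0$ generate the unit-speed rotations about $o$. The number
\[I=\Flux(Y_1)^2+\Flux(Y_2)^2-\Flux(Y_0)^2\]
is the squared length of the flux for the invariant Lorentzian form of $\mathfrak{sl}_2(\R)^*$. So it is independent of these choices and invariant under isometries.

\section{The construction of tilted unduloids}\label{sec:construction}

In this section we find all solutions of~\eqref{eqn:constraints} and~\eqref{eqn:system} with $G=0$. We will see that each of them closes up into an embedded annulus, with no period problem to solve.

\subsection{Separating the variables}
Put $\zeta=u-i\nu$ and $\chi=F+i\beta$. Let $\mathcal N$ be the $4$-manifold of those $U=(\zeta,\chi,b,\alpha)$ satisfying~\eqref{eqn:constraints}. For $G=0$ the system becomes
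\begin{equation}\label{eqn:flows}
\begin{aligned}
\zeta_x&=i\alpha\zeta,&\chi_x&=i\alpha\chi,&b_x&=0,&\alpha_x&=\tfrac12\pIm(\chi^2-\eps^2\zeta^2),\\
\zeta_y&=b\chi,&\chi_y&=\eps^2b\zeta,&b_y&=-\pRe(\bar\zeta\chi),&\alpha_y&=0.
\end{aligned}
\end{equation}
These two vector fields are tangent to $\mathcal N$. They commute, because the second one is invariant under simultaneous rotations of $\zeta$ and $\chi$ and preserves $\alpha$ and $\chi^2-\eps^2\zeta^2$. Both preserve $\pIm(\bar\zeta\chi)$ and the proper function $|\chi|^2+\eps^2b^2$. In particular they are complete, and the solutions we seek are the orbits of an action of $\R^2$ on $\mathcal N$.

\begin{lemma}\label{lem:pendulum}
There is a smooth function $\omega:\mathcal N\to(0,\infty)$ such that the $x$-orbit of each $U\in\mathcal N$ is $\omega(U)$-periodic.
\end{lemma}

\begin{proof}
Along the orbit, $\zeta=e^{i\theta}\zeta_0$ and $\chi=e^{i\theta}\chi_0$ with $\theta'=\alpha$ and $\theta(0)=0$. We have $(\theta')^2=\mathcal P(\theta)$ and $\theta''=\frac12\mathcal P'(\theta)$, where
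\[\mathcal P(\theta)=\bigl(\pIm e^{i\theta}\chi_0\bigr)^2-\eps^2\bigl(\pIm e^{i\theta}\zeta_0\bigr)^2-1+\eps^2.\]
This function is non-negative at $0$ and negative where its first term vanishes. Hence $\mathcal P=\lambda^2-B\sin^2(\theta-\theta_*)$ with $0\leq\lambda^2<B$, and $\lambda^2$ and $B$ depend smoothly on $U$. So $\theta$ is an oscillating pendulum, at rest if $\lambda=0$, with period
\begin{equation}\label{eqn:period}
\omega=\int_0^{2\pi}\frac{\df\varphi}{\sqrt{B-\lambda^2\sin^2\varphi}}.\qedhere
\end{equation}
\end{proof}

We take $\lambda\geq0$, so that $\lambda=\max\alpha$. From~\eqref{eqn:flows} we get $b_{yy}=-(|\chi|^2+\eps^2|\zeta|^2)b$, where $|\chi|^2\geq1-\eps^2$. Thus $b$ has a zero, which we place at $y=0$. Along $y=0$ the function $\bar\zeta\chi$ is a constant $-c_1+ic_2$. With $c=(c_1,c_2)$, the first integrals give, at every point,
\begin{equation}\label{eqn:integrals}
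|c|^2=|\chi|^2+\eps^2b^2,\qquad c_1^2=b^2(|\chi|^2+\eps^2)+\bigl(\pRe\bar\zeta\chi\bigr)^2.
\end{equation}
It follows that $b=c_1g(y)$, where
\begin{equation}\label{eqn:g}
g''=-(|c|^2+\eps^2-2\eps^2c_1^2g^2)g,\qquad g(0)=0,\quad g'(0)=1.
\end{equation}
Let $\frac\ell2$ be the first positive zero of $g$. Then $g$ is odd about $0$ and about $\frac\ell2$, and $\ell$ depends continuously on $c$. By uniqueness in~\eqref{eqn:flows}, $\zeta$ and $\chi$ are even about these two values of $y$.

Along $y=0$ the vector $v=(\nu,u)$ has unit length, and
\begin{equation}\label{eqn:profile}
\beta=\langle c,v\rangle,\qquad\alpha^2=\langle c,v\rangle^2-D^2,\qquad\text{where }D^2=\nu^2+(1-\eps^2)u^2.
\end{equation}
Thus $\lambda^2$ is the largest eigenvalue of the quadratic form $\langle c,v\rangle^2-D^2$, the other one being negative. The eigenvalue equation says that $c$ lies on the ellipse
\[\mathcal E_\lambda=\Bigl\{\tfrac{c_1^2}{1+\lambda^2}+\tfrac{c_2^2}{1-\eps^2+\lambda^2}=1\Bigr\},\]
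and that the unit eigenvector $v_*$ with $\langle c,v_*\rangle>0$ is the outer normal of $\mathcal E_\lambda$ at $c$. The orbit passes through the point of $\mathcal N$ given by $b=0$, $v=v_*$, $\alpha=\lambda$ and $\chi=(-c_1+ic_2)\zeta$. Conversely, these formulas define a point of $\mathcal N$ for each $c\in\mathcal E_\lambda$.

Up to isometries and translations of the parameter, the immersions with $G=0$ therefore form a family $X_c:\R^2\to\h^2\times\R$, with $c\in\bigcup_{\lambda\geq0}\mathcal E_\lambda$. Reversing $x$ changes the sign of $c_2$, and reflecting in a slice changes the sign of $c$. So we may assume $c_1,c_2\geq0$.

\subsection{The plane of symmetry}

\begin{proposition}\label{prop:distance}
There are Fermi coordinates about a vertical plane $P$ such that, along $X_c$,
\begin{equation}\label{eqn:distance}
\sinh r=\rho g,\qquad\overline\nabla\sinh r=gFe_1+g'e_2-\beta gN+\eps\rho g(\nu\xi-N).
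\end{equation}
\end{proposition}

\begin{proof}
Call $\phi$ and $V=V_1e_1+V_2e_2+V_3N$ the two right-hand sides. The definitions of $F$ and $G$ give $\df\phi=\langle V,\df X_c\rangle$. Moreover $\langle V,\xi\rangle=bg'-gb_y=0$. By~\eqref{eqn:rho}, \eqref{eqn:integrals} and the energy integral of~\eqref{eqn:g},
\[|V|^2-\phi^2=(g')^2+g^2(|\chi|^2+\eps^2)=1.\]
For $\partial\in\{\partial_x,\partial_y\}$, consider $Z=\overline\nabla_\partial V-\phi\,(\partial-\df h(\partial)\xi)$. The three identities above show that $Z$ is orthogonal to $\xi$ and to $V$. Using~\eqref{eqn:shape} and $\langle T,V\rangle=-\nu V_3$, we compute
\begin{align*}
\langle S\partial_x,V\rangle&=\alpha V_1+\eps(1-\nu^2)\phi_x+\eps\nu h_xV_3,\\
\langle S\partial_y,V\rangle&=\beta V_2+\eps(1-\nu^2)\phi_y+\eps\nu h_yV_3,\\
(V_3)_x&=-\alpha Fg-\eps(1-\nu^2)\phi_x-2\eps\phi\nu\alpha u,\\
(V_3)_y&=\eps^2\nu bg-\beta g'-\eps(1-\nu^2)\phi_y-2\eps\phi\nu\beta b.
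\end{align*}
By~\eqref{eqn:rho} we have $\eps V_3+\phi=\eps\alpha g$ and $\rho(\beta-\alpha)=\eps$. Adding up, in both cases
\[\langle Z,N\rangle=\partial V_3+\langle S\partial,V\rangle+\phi\nu\,\df h(\partial)=0.\]
Along $y=0$ we have $V=e_2$, so $\xi$, $V$ and $N$ are independent wherever $u\neq0$ on that line. By analyticity, $Z\equiv0$ unless $u$ vanishes along the whole line. That happens only for $c=(1,0)$, where $Z\equiv0$ by continuity in $c$.

In the hyperboloid model of $\h^2$, the equations $Z=0$ and $\df\phi=\langle V,\df X_c\rangle$ say that $a=V-\phi\,\Pi(X_c)$ is a constant vector of Minkowski space. It satisfies $\langle a,a\rangle=1$ and $\langle a,\Pi(X_c)\rangle=\phi$. This is~\eqref{eqn:distance} for the geodesic $\Gamma=a^\perp\cap\h^2$.
\end{proof}

Thus $X_c$ meets $P$ orthogonally along $y=0$ and $y=\frac\ell2$. By the symmetry of the data, the reflections of $\R^2$ in these two lines both correspond to the reflection in $P$. Consequently $X_c$ is $\ell$-periodic in $y$, and it defines an annulus.

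By Lemma~\ref{lem:pendulum}, $X_c(x+\omega,y)$ is the image of $X_c(x,y)$ under an isometry preserving $\xi$, $a$ and the orientation. This is the translation in $(s,t)$ by some vector $\tau$. Orient $s$ so that $\partial_s=\partial_r\times\xi$ on $P$. Since $e_2=\partial_r$ on $y=0$ and $e_2=-\partial_r$ on $y=\frac\ell2$, the vector $\df\Phi(e_1)$ equals $(\nu,u)$ on the first line and $(-\nu,u)$ on the second. On the second line $\bar\zeta\chi=c_1+ic_2$, whence $\beta=c_2u-c_1\nu$. On both lines we obtain
\begin{equation}\label{eqn:graph}
\partial_x\langle c,\Phi\circ X_c\rangle=\rho\beta>0.
\end{equation}
In particular $\langle c,\tau\rangle>0$, so the annulus is properly immersed.

\subsection{Embeddedness}

\begin{proposition}\label{prop:embedded}
The map $X_c$ is an embedding of $\R\times(\R/\ell\Z)$, and its image is a bigraph over a strip of $P$.
\end{proposition}

\begin{proof}
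On $\Omega=\R\times(0,\frac\ell2)$ we have $r>0$ and $V_3=-g(\beta+\eps\rho(1-\nu^2))<0$. So $\Phi\circ X_c$ is a local diffeomorphism on $\Omega$, and it is proper on $\overline\Omega$. By~\eqref{eqn:graph}, it maps the two boundary lines onto entire graphs over the line $\R c$. Its degree is therefore $0$ at points above or below both graphs, and $\pm1$ at points strictly between them. All preimages count with the same sign and the image of $\Omega$ is open. Hence $\Omega$ is mapped injectively into the set of points strictly between the graphs. The image is connected and projects onto all of $\R c$, so the two graphs are disjoint. The statement follows by reflection in $P$.
\end{proof}

\subsection{The axis and the flux}

\begin{proposition}\label{prop:axis}
Fix $\lambda\geq0$. As $c$ runs over the arc of $\mathcal E_\lambda$ from $c_1=0$ to $c_2=0$, the angle between $\tau$ and the vertical increases strictly from $0$ to $\frac\pi2$.
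\end{proposition}

\begin{proof}
We have $\tau=\int_0^\omega\rho v\,\df x$ along $y=0$. If $\lambda=0$, then $v\equiv v_*$ and the claim is clear. Assume $\lambda>0$ and regard $v$ as a function of its angle $\theta$. We have $\rho=\eps(\alpha+\beta)/D^2$ and $\df\theta=\alpha\,\df x$. The term $\eps v\,\df\theta/D^2$ integrates to zero over an oscillation, so
\[\tau=\eps\oint\frac{\beta v}{D^2\alpha}\,\df\theta,\qquad\omega=\oint\frac{\df\theta}{\alpha}.\]
We take these integrals over a thin contour in the complex $\theta$-plane around the interval of oscillation, which allows us to differentiate under the integral sign. From~\eqref{eqn:profile} we get
\[\frac{\partial\tau_i}{\partial c_j}=-\eps\oint\frac{v_iv_j}{\alpha^3}\,\df\theta.\]
Let $e$ be the unit tangent of the arc, which is orthogonal to $v_*$. Then $v=\cos(\theta-\theta_*)v_*\pm\sin(\theta-\theta_*)e$ and $\alpha^2=\lambda^2-B\sin^2(\theta-\theta_*)$. The component of $\df\tau(e)$ along $v_*$ is a multiple of $\oint\df(1/\alpha)=0$. Therefore
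\[\df\tau(e)=-\eps\Bigl(\oint\frac{\sin^2(\theta-\theta_*)}{\alpha^3}\,\df\theta\Bigr)e=-2\eps\frac{\partial\omega}{\partial B}\,e,\]
which is a positive multiple of $e$ by~\eqref{eqn:period}. So $\tau_1$ increases strictly and $\tau_2$ decreases strictly along the arc. Finally, the symmetries of~\eqref{eqn:profile} give $\tau_1=0$ if $c_1=0$, and $\tau_2=0$ if $c_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $\Sigma_{\lambda,\vartheta}$ be the image of $X_c$ for the unique $c\in\mathcal E_\lambda$ in the first quadrant such that $\tau$ makes angle $\vartheta$ with the vertical. The map $c\mapsto(\lambda,\vartheta)$ is a proper continuous bijection, so the family is continuous. The angle $\vartheta$ is an invariant of the surface. So is $\lambda=\max\alpha$, because $Q$ determines $x$ and $y$ up to signs and translations.

A $1$-parameter group of symmetries acts by translations in $(x,y)$, and the data are independent of $x$ exactly when $\alpha$ is constant, that is, when $\lambda=0$. This gives~(i). If $c_1=0$, the data are independent of $y$, so the surface is invariant under a circle of isometries, which must be rotations. Conversely, a rotational surface at bounded distance from a geodesic has a vertical axis. This gives~(ii), and the rest is Proposition~\ref{prop:embedded}.
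\end{proof}

\begin{remark}\label{rmk:spheres}
Let $\lambda\to\infty$. Since $1-\eps^2\leq B-\lambda^2\leq1$ and $|c|\sim\lambda$, we have $\omega=O(\lambda^{-1}\log\lambda)$ and $\ell\sim2\pi/\lambda$. Where $\alpha\leq\sqrt\lambda$ we have $\rho=O(\sqrt\lambda)$, so these necks shrink to points. Elsewhere $\rho\to\infty$ and $S$ stays bounded. There the curve $y=0$ turns by an angle tending to $\pi$, and its curvature $\alpha/\rho$ tends to $D^2/(2\eps)$, which is the curvature of a meridian of the $H$-sphere. This is the degeneration into a chain of spheres expected in~\cite{Vrzina}. It will not be used below.
\end{remark}

\begin{lemma}\label{lem:flux}
Along a curve $x=\mathrm{const}$ of $X_c$, the Killing fields orthogonal to $P$ have zero flux, and $\Flux(\partial_s)=\eps c_1\int_0^\ell g^2$. Hence $I=\eps^2c_1^2\bigl(\int_0^\ell g^2\bigr)^2$, which vanishes exactly for rotational unduloids.
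\end{lemma}

\begin{proof}
The first claim follows from the symmetry about $P$. For $Y=\xi\times\overline\nabla\sinh r=-\partial_s$ we can take $\eta_Y=-\sinh r\,\df t$. By~\eqref{eqn:distance} and~\eqref{eqn:rho}, the integrand of the flux is
\[\rho(bV_3-\nu V_2)+\eps^{-1}\rho^2bg=-(\rho\nu g)_y+\rho(\alpha-\beta)bg=-(\rho\nu g)_y-\eps c_1g^2.\qedhere\]
\end{proof}

\section{The geometry of annular ends}\label{sec:ends}

Throughout this section $E$ is an annular end as in Theorem~\ref{thm:ends}. Our aim is to show that its translates subconverge smoothly to complete annuli. The letter $C$ stands for constants that may depend on $E$.

We use the following \emph{height estimate}: there is $C_0=C_0(H)$ such that a compact connected embedded $H$-surface whose non-empty boundary lies in a plane stays within distance $C_0$ of that plane. See~\cite{AEG} for slices. For vertical planes, see~\cite[Theorem~6.2]{EGR} and the comment after its statement in the introduction of that paper. Applying the estimate to a nearby transversal plane, we get:
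\begin{itemize}
\item[($*$)] If $p\in E$ lies in a half-space $\mathcal H$ at distance greater than $C_0$ from $\partial\mathcal H$, then $E\cap\mathcal H$ contains a path from $p$ to $\partial E$ or a divergent path starting at $p$.
\end{itemize}
We call $\mathcal H$ \emph{large} if $E\cap\mathcal H$ contains a divergent path.

\subsection{Sweeping by spheres}
An \emph{$H$-ball} is the closed region bounded by a rotational $H$-sphere. Let $R$ be the largest distance from its centre to its points. The next lemma is due to Meeks~\cite{Meeks} in $\R^3$, see also~\cite{KKS,KK,NR}. We include the proof because we need it for arbitrary loops of spheres.

\begin{lemma}\label{lem:meeks}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $\gamma$ is a loop that is null-homologous in $E$, and $\delta$ is a loop of $\h^2\times\R$ at distance greater than $R$ from $\gamma$, then their linking number is zero.
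\item Two large half-spaces are at distance at most $2R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After a small perturbation, $\gamma$ bounds an integer combination of relatively compact components of $E-\gamma$. So it suffices to show that $\delta$ has zero intersection number with each compact connected subsurface $A\subset E$ whose boundary is at distance greater than $R$ from $\delta$.

Let $\mathcal B_\mu$, $\mu\in\R$, be the $H$-ball centred at $\delta(\mu)$. On a neighbourhood of $\mathcal B_\mu$ there is an integer-valued function, locally constant off $A$, which increases by $1$ on crossing $A$ in the direction of $N$. Choose it by continuation in $\mu$, and let $j(\mu)$ be its minimum on the interior of $\mathcal B_\mu$. After one turn, $j$ changes by the intersection number, so we must show that $j$ is locally constant.

Clearly $j(\mu')\leq j(\mu)$ for $\mu'$ near $\mu$. Suppose the inequality is strict along a sequence $\mu'\to\mu$. Then a region with a value smaller than $j(\mu)$ accumulates at some $p\in A\cap\partial\mathcal B_\mu$ and misses the interior of $\mathcal B_\mu$. Near $p$, the ball thus lies on the side of $A$ to which $N$ points. By the maximum principle and unique continuation, $A$ contains the sphere $\partial\mathcal B_\mu$, which is impossible.

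(b) Otherwise some plane $P'$ separates the half-spaces and is at distance greater than $R$ from both. Take a divergent path in each half-space and join their initial points by an arc $\gamma_0\subset E$. Take a disk in $P'$ containing $\gamma_0\cap P'$ whose boundary $\delta$ is at distance greater than $R$ from $\gamma_0$. Now join the two paths by a second arc, in a subend at distance greater than $R$ from the disk. We can let this arc wind around $E$ so that the resulting loop is null-homologous. The loop links $\delta$ once, contradicting~(a).
\end{proof}

\begin{proposition}\label{prop:staircase}
Up to an isometry, there are Fermi coordinates and constants $C,L$ such that $E\subset\{|r|\leq C,\ s\geq0,\ t\geq0\}$ and no points $p,q\in E$ satisfy
\begin{equation}\label{eqn:staircase}
s(q)-s(p)\geq L\quad\text{and}\quad t(p)-t(q)\geq L.
\end{equation}
\end{proposition}

\begin{proof}
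By~($*$) and Lemma~\ref{lem:meeks}(b), $t$ is bounded on one side, so we can assume $t\geq0$. If $\Pi(E)$ is bounded, the first claim is clear. Otherwise $\Pi(E)$ accumulates at an ideal point $o$. By~($*$), every half-space lying over a neighbourhood of $o$ is large. So a half-space whose projection does not have $o$ in its ideal closure is not large. Let $\mathcal C$ be the convex hull of $\Pi(\partial E)\cup\{o\}$. Applying~($*$) to the half-spaces at positive distance from $\mathcal C\times\R$, we see that $\Pi(E)$ lies within distance $C_0$ of $\mathcal C$. Hence it is at bounded distance from a ray, and the first claim follows.

Put $R'=R+1$ and take $L>2(R'+C_0+\max_{\partial E}(s+t))$. Assume that~\eqref{eqn:staircase} holds, and let $m=(m_1,m_2)$ be the midpoint of $\Phi(p)$ and $\Phi(q)$. Then $m_1,m_2\geq\frac L2$. By~($*$), there are divergent paths from $q$ in $\{s>m_1+R'\}$ and from $p$ in $\{t>m_2+R'\}$. Joining them far away, we get a path in $E$ from $q$ to $p$ that avoids
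\[\{s\leq m_1+R',\ t\leq m_2+R'\}.\]
By Lemma~\ref{lem:meeks}(b), the half-spaces $\{s<m_1-R'\}$ and $\{t<m_2-R'\}$ are not large. So~($*$) joins $p$ to $\partial E$ in the first one and $q$ to $\partial E$ in the second one. This gives a path in $E$ from $p$ to $q$ that avoids
\[\{s\geq m_1-R',\ t\geq m_2-R'\}.\]
The two paths form a loop $\gamma$, which we can make null-homologous as before. The curve $\Phi(\gamma)$ winds once around $m$ and stays at distance at least $R'$ from it. Close up a long arc of the geodesic $\Phi^{-1}(m)$ far away from $\gamma$. The resulting loop contradicts Lemma~\ref{lem:meeks}(a).
\end{proof}

Write $f=s+t$. The proposition implies that
\begin{equation}\label{eqn:thin}
\operatorname{dist}(p,q)\leq C(1+|f(p)-f(q)|)\qquad\text{for all }p,q\in E.
\end{equation}

\subsection{Area and curvature estimates}
The area bound below comes from a catenoid-like barrier in the first variation formula, in the manner of White~\cite{White}. The curvature bound follows the blow-up strategy of~\cite{KKS,HLR}.

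\begin{proposition}\label{prop:estimates}
The area of $E$ in balls of radius $1$ is uniformly bounded, and so is $|S|$.
\end{proposition}

\begin{proof}
Close $\partial E$ by a compact $2$-chain. The resulting cycle bounds an integer-valued function, which is constant on each side of a subend. So, outside a large ball, $E$ is the boundary of an open set $W$ into which $N$ points.

Let $p\in E$ be far from that ball, and set $m=\Phi(p)+(L+1,-L-1)$ and $\varrho=|\Phi-m|$. By Proposition~\ref{prop:staircase}, $\varrho\geq1$ on $E$. On $\{\varrho\geq1\}$, the function $\varphi=\varrho^{-1}-\log\varrho$ has bounded first and second derivatives in $(s,t)$, and $\varphi_{ss}+\varphi_{tt}=\varrho^{-3}$. We also have
\[\Hess\cosh r=\cosh r\,(\df r^2+\sinh^2r\,\df s^2),\qquad\Hess s=-2\tanh r\,\df r\,\df s.\]
Put $\kappa=1-\langle N,\partial_r\rangle^2+\tanh^2r$. The trace of $\Hess\cosh r$ on $TE$ is at least $\frac\kappa2$, and the trace of $\Hess\varphi$ is $\varrho^{-3}+O(\kappa)$. So there is an absolute constant $\delta>0$ such that $\psi=\cosh r+\delta\varphi$ satisfies $\Div_E\overline\nabla\psi\geq\delta\varrho^{-3}$.

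Choose a smooth non-decreasing function $\eta$ that vanishes near $-\infty$ and equals $1$ on the values of $\psi$ in the ball $B(p,1)$. Let $Z$ be $\eta(\psi)\overline\nabla\psi$, multiplied by a cut-off that equals $1$ on $\{|r|\leq C,\ \varrho\geq1\}$ and is supported in $\{|r|\leq C+1,\ \varrho\geq\frac12\}$. This field has compact support, and it is independent of $p$ up to translations in $(s,t)$. Moreover $\Div_EZ\geq\delta\eta(\psi)\varrho^{-3}$. Therefore
\[C^{-1}\Area(E\cap B(p,1))\leq\int_E\Div_EZ=-2H\int_E\langle Z,N\rangle=2H\int_W\Div Z\leq C.\]

Now suppose that $|S|$ is unbounded. Rescale around points $p_n$ of almost maximal curvature by the factors $1/\delta_n=|S|(p_n)\to\infty$. By the area bound and the monotonicity formula, a subsequence converges smoothly, with finite multiplicity, to a non-flat properly embedded minimal surface of $\R^3$ with quadratic area growth. The limit is two-sided, so its compact domains lift to $E$ and it has genus zero. The properly embedded minimal surfaces of genus zero are the plane, the catenoid, the helicoid and Riemann's examples~\cite{MPR}. The last two have cubic area growth, so the limit is a catenoid.

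The waist of the catenoid has a non-zero flux vector $a$, and it lifts to simple loops $\gamma_n\subset E$. Computing the fluxes along $\gamma_n$ with base point $\Pi(p_n)$, we find
\[I+\Flux(\xi)^2=\delta_n^2\bigl(|a|^2+o(1)\bigr).\]
These numbers are positive and tend to zero. But a simple loop of $E$ is homologous to $0$ or to $\pm\partial E$, so they take at most two values. This is a contradiction.
\end{proof}

\subsection{Tame annuli}
A conformal $H$-immersion of $[0,\infty)\times(\R/\ell\Z)$ or of $\R\times(\R/\ell\Z)$, with metric $e^{2w}(\df x^2+\df y^2)$, will be called \emph{tame} if it satisfies the following conditions.
\begin{enumerate}[label=(T\arabic*)]
\item $w$ and $S$ are bounded, together with all their derivatives.
\item For some Fermi coordinates, possibly with $t$ reversed, and some $C>0$, we have $|r|\leq C$ and, whenever $x(q)\geq x(p)$,
\[s(q)\geq s(p)-C,\quad t(q)\geq t(p)-C,\quad f(q)-f(p)\geq\tfrac1C(x(q)-x(p))-C.\]
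\end{enumerate}
Limits of embedded surfaces may touch themselves from outside. Following~\cite{KKS,Mazet}, a proper $H$-immersion is \emph{weakly embedded} if its image is the boundary of an open set $W$ with the following local structure. Through each point of the image there pass either one sheet, or two tangent sheets with opposite normals. Near that point, $W$ is the disjoint union of the sides of these sheets to which their normals point. Two different sheets cannot share an open set, because their mean curvature vectors would be opposite. A \emph{tame annulus} is a weakly embedded tame immersion of $\R\times(\R/\ell\Z)$.

\begin{proposition}\label{prop:tame}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $E$ has a tame conformal parametrization.
\item Every properly embedded $H$-annulus is a tame annulus.
\item Let $X$ parametrize $E$ or a tame annulus, and let $x_n\to\infty$. After translations in $(s,t)$, a subsequence of $X(x+x_n,y)$ converges smoothly on compact sets to a tame annulus.
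\end{enumerate}
\end{proposition}

\begin{proof}
(a) By~\eqref{eqn:thin} and Proposition~\ref{prop:estimates}, the sets $E\cap\{j<f<j+1\}$ have bounded area. So $E$ is parabolic, and hence conformally a half-cylinder. By the coarea formula, for large $j$ these sets contain essential simple loops $\gamma_j$ of bounded length. The annulus between $\gamma_j$ and $\gamma_{j+1}$ has bounded extrinsic diameter by the height estimate. The area and curvature bounds then show that it has bounded diameter for the intrinsic distance $d_E$. These annuli cover a subend. Thus every point lies on an essential loop of bounded length, and
\begin{equation}\label{eqn:intrinsic}
d_E(p,q)\leq C(1+|f(p)-f(q)|).
\end{equation}

Elliptic regularity bounds all covariant derivatives of $S$. So each point away from $\partial E$ is the centre of an injective conformal chart, defined on the unit disk, in which the metric is uniformly controlled. In such a chart $z=x+iy$ is univalent, and its image contains no disk of radius greater than $\frac\ell2$. Koebe's theorems bound $|z'|$ from above and bound all derivatives of $\log|z'|$ at the centre. Hence $w\geq-C$, and the covariant derivatives of $w$ are bounded. In particular, $w$ has bounded oscillation along each of the above loops. The integral of $e^{-w}$ along such a loop is at least $\ell$, so $w\leq C$. This proves~(T1).

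Now~\eqref{eqn:intrinsic} gives $|x(p)-x(q)|\leq C(1+|f(p)-f(q)|)$. As $f$ is Lipschitz and tends to $+\infty$, this yields the last inequality in~(T2). The other two follow from it and Proposition~\ref{prop:staircase}.

(b) Both ends are parabolic, so the annulus is conformally $\R\times(\R/\ell\Z)$, and~(a) applies to its two halves. Along each of them, $t$ is bounded or diverges, and $\Pi$ is bounded or tends to an ideal point. By the height estimate, $t$ cannot tend to the same infinity along both ends, and $\Pi$ cannot tend to the same ideal point. Choose $\Gamma$ with the ideal points that occur among its endpoints, and orient $s$ and $t$ accordingly. On each end, the new coordinates differ from the old ones by signs and bounded functions. So~(T2) holds on the whole annulus.

(c) Convergence follows from~(T1), and both conditions pass to the limit. By~(T2), the limit is proper and contains all accumulation points of the translated surfaces. Its sheets through a given point are tangent, and they are limits of ordered graphs with alternating normals. Two consecutive sheets whose normals point at each other cannot touch, because $H>0$. So there are at most two sheets, and their normals point away from each other. The limit of the translates of $W$ has the required structure.
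\end{proof}

\section{The classification of annuli}\label{sec:classification}

Here we prove that every tame annulus $\Sigma$ is an unduloid. Note that $W$ contains no $H$-ball, since moving the ball until it touches $\Sigma$ would contradict the maximum principle. So $W$ lies within distance $R$ of $\Sigma$.

\subsection{Alexandrov reflection}
Let $\Lambda$ be an oriented geodesic of $\h^2$, and let $Y_\Lambda$ generate the translations along it. Put $J_\Lambda=\langle Y_\Lambda,N\rangle$, and let $\sigma=\sigma_\Lambda$ be the arc-length parameter of the orthogonal projection onto $\Lambda$. The reflection $\refl_a$ in the vertical plane $\{\sigma=a\}$ preserves each orbit of $Y_\Lambda$.

A \emph{pair} is an element $(p,q)\in\Sigma\times\Sigma$ whose images lie on the same orbit, with $J_\Lambda(p)=0$ in case $p=q$. Its \emph{midpoint} is $\frac12(\sigma(p)+\sigma(q))$. A limit of pairs is a pair, also when the immersion varies smoothly. The next two lemmas adapt the Alexandrov function of~\cite{KKS} and its use in~\cite[\S4]{Mazet}.

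\begin{lemma}\label{lem:alexandrov}
Consider the orbits whose height lies in a given open interval, and assume that each of them eventually leaves $\overline W$ in both directions. If the midpoints of the pairs on these orbits attain a maximum $a$, then $\refl_a$ induces an isometric involution $\iota$ of $\Sigma$. Moreover, $(p,\iota(p))$ is a pair with midpoint $a$ for every $p\in\Sigma$.
\end{lemma}

\begin{proof}
Each of these orbits meets $\Sigma\cap\{\sigma>a\}$ in at most one point $p'$, and does so transversally. As $\sigma$ decreases, the orbit enters $W$ at $p'$ and cannot meet $\Sigma$ again before $\refl_a(p')$. So the open arc from $p'$ to $\refl_a(p')$ lies in $W$.

Let $(p,q)$ attain the maximum, with $\sigma(p)\geq\sigma(q)$. If $\sigma(p)>a$, then $\refl_a$ maps the mean convex side of the sheet through $p$ into $W$. So the reflected sheet touches one of the sheets through the image of $q$ from its mean convex side, with the same normal.

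If $\sigma(p)=a$, then $p$ and $q$ have the same image, and $Y_\Lambda$ is tangent there. Indeed, an orbit crossing a double point transversally lies in $W$ on both sides, and it would meet $\Sigma$ again in $\{\sigma>a\}$. The sheet through $p$ is thus orthogonal to $\{\sigma=a\}$. The arcs above show that the reflection of its half $\{\sigma\geq a\}$ lies on the mean convex side of its other half.

By the interior or boundary maximum principle, $\Sigma$ and $\refl_a(\Sigma)$ share an open set. They coincide because they are complete and analytic. Different points of $\Sigma$ define different germs, so $\refl_a$ lifts to an involution $\iota$. If $\iota(p)=p$, then $\refl_a$ preserves $N(p)$, so $J_\Lambda(p)=0$.
\end{proof}

We now attach a point $o_+\in\h^2\cup\partial_\infty\h^2$ to the end $x\to+\infty$. If $s$ is unbounded on this end, then by~(T2) the projection $\Pi$ converges to an ideal point, which we call $o_+$. Otherwise we say that the end is \emph{vertical}. In that case $t\to+\infty$ along it, while $t$ is bounded above on the other end, and $o_+$ is given by the next lemma. The point $o_-$ is defined likewise.

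\begin{lemma}\label{lem:vertical}
If the end $x\to+\infty$ is vertical, there is $o_+\in\h^2$ with the following property. For every $\Lambda$, the largest midpoint $A(t)$ of a pair at height $t$ tends to $\sigma_\Lambda(o_+)$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
At large heights $\overline W$ has bounded projection. There every point of $\Sigma$ belongs to a pair, and $A$ is well defined and bounded. If $t_1<t<t_2$ are large, then $A(t)\leq\max\{A(t_1),A(t_2)\}$. Otherwise the maximum $a$ of $A$ on $[t_1,t_2]$ would be attained only in the interior, whereas Lemma~\ref{lem:alexandrov} would give $A(t_1)\geq a$. It follows that $A$ has a limit $a_\Lambda$.

Fix a limit $\Sigma_\infty$ of vertical translates of the end, independently of $\Lambda$. It is a tame annulus with bounded projection, and it has a pair with midpoint $a_\Lambda$. On $\Sigma_\infty\cap\{\sigma>a_\Lambda\}$, the Jacobi function $J_\Lambda$ is locally a limit of functions without zeros. It does not vanish identically, since $\Pi(\Sigma_\infty)$ is bounded. By the maximum principle, it has no zeros in this set. So a pair of $\Sigma_\infty$ with midpoint greater than $a_\Lambda$ would consist of two different points, with the orbit transversal at one of them. Such a pair would persist on the approximating surfaces, which is impossible.

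Lemma~\ref{lem:alexandrov} now shows that $\Sigma_\infty$ is symmetric about $\{\sigma=a_\Lambda\}$. This plane must pass through the circumcentre $o_+$ of $\Pi(\Sigma_\infty)$.
\end{proof}

\begin{proposition}\label{prop:symmetry}
$\Sigma$ lies at bounded distance from a vertical plane of symmetry $P=\Gamma\times\R$. After a translation in $y$, the reflection in $P$ acts as $y\mapsto-y$. The preimage of $P$ is $\{y=0\}\cup\{y=\frac\ell2\}$, and this is also the zero set of $J_\Lambda$ for every $\Lambda$ orthogonal to $\Gamma$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be a geodesic whose closure contains $o_+$ and $o_-$. Then $\overline W$ is at bounded distance from $P$. Let $\Lambda$ be orthogonal to $\Gamma$, with $P=\{\sigma=0\}$. All orbits of $Y_\Lambda$ leave $\overline W$ in both directions.

Along any divergent sequence of pairs, the upper limit of the midpoints is at most $0$. If one of the two points diverges along a vertical end, this is Lemma~\ref{lem:vertical}. If it diverges along a non-vertical end, the projection of the orbit moves infinitely far from $\Lambda$. Both points stay at bounded distance from $P$, so $\sigma\to0$ at both.

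If some midpoint were positive, the midpoints would therefore attain a positive maximum $a$. Lemma~\ref{lem:alexandrov} would then provide divergent pairs with midpoint $a$, a contradiction. Reversing $\Lambda$, we conclude that all midpoints are zero. By Lemma~\ref{lem:alexandrov}, $\Sigma$ is symmetric about $P$.

The involution $\iota$ is anticonformal. It moves points a bounded distance in the ambient space, so it preserves each end by~(T2). Hence we can assume that $\iota(x,y)=(x,-y)$. The zeros of $J_\Lambda$ lie in $P$, since they define pairs. At a point $p$ lying in $P$, the proof of Lemma~\ref{lem:alexandrov} applied to $(p,\iota(p))$ gives $J_\Lambda(p)=0$. Then $p$ and $\iota(p)$ have the same image and the same normal, so $\iota(p)=p$. Conversely, the fixed points of $\iota$ lie in $P$.
\end{proof}

\subsection{Uniqueness}
The following Liouville-type argument is that of Berestycki, Caffarelli and Nirenberg~\cite{BCN}.

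\begin{lemma}\label{lem:liouville}
In the situation of Proposition~\ref{prop:symmetry}, let $\psi$ be a bounded Jacobi function that is odd in $y$. Then $\psi$ is a constant multiple of $J_\Lambda$ for each $\Lambda$ orthogonal to $\Gamma$. If $\Sigma$ is not rotational, then $\psi=0$.
\end{lemma}

\begin{proof}
By Hopf's lemma, $J=J_\Lambda$ vanishes exactly to first order along the two fixed lines. So $k=\psi/J$ is smooth, and $\Div(J^2\nabla k)=0$ in the flat metric. For any cut-off function $\eta(x)$, integration by parts gives
\[\int\eta^2J^2|\nabla k|^2\leq4\int\psi^2(\eta')^2.\]
If $\eta=1$ on $[-n,n]$, $\eta=0$ outside $[-2n,2n]$ and $|\eta'|\leq\frac2n$, the right-hand side is $O(\frac1n)$. Thus $k$ is constant.

If $\psi\neq0$, the functions $J_\Lambda$ of two different geodesics are proportional. So some non-zero Killing field orthogonal to $P$ is tangent to $\Sigma$, and its orbits in $\Sigma$ stay at bounded distance from $P$. This field is not parabolic, and it is not hyperbolic because its axis would have to be $\Gamma$. Hence it generates rotations.
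\end{proof}

\begin{proposition}\label{prop:classification}
Every tame annulus is an unduloid. More precisely, after a dilation of the parameter, $Q=-\df z^2$, $G=0$, and $\ell$ is the period defined in Section~\ref{sec:construction}.
\end{proposition}

\begin{proof}
By~(T1), $Q/\df z^2$ is a bounded holomorphic function on the cylinder, so it is a constant $q$. The symmetry shows that $q$ is real.

Suppose that $q\geq0$. Along the two fixed lines this reads $S_{11}+\eps u^2\geq S_{22}=\eps^{-1}-S_{11}$. So these curves of the flat plane $P$ have curvature $S_{11}\geq\frac12(\eps^{-1}-\eps)>0$ towards $W$. Let $\Omega$ be a component of $W\cap P$. A shortest path between two of its points, in its intrinsic completion, cannot touch the strictly convex boundary. So $\Omega$ is convex. But its boundary contains a proper curve of infinite total curvature, which is impossible.

Hence we can assume that $q=-1$. The function $G$ is bounded by~(T1) and odd in $y$, and it is a Jacobi function by Corollary~\ref{cor:jacobi}. If $\Sigma$ is not rotational, then $G=0$ by Lemma~\ref{lem:liouville}. If it is rotational, the rotations act by translations in $y$, so $w_y=h_y=0$ and again $G=0$. By Section~\ref{sec:construction}, $\Sigma$ covers an unduloid. The covering has degree one because $\Sigma$ is weakly embedded.
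\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniqueness}]
Combine Propositions~\ref{prop:tame}(b) and~\ref{prop:classification} with Theorem~\ref{thm:existence}.
\end{proof}

\section{The asymptotic behaviour of annular ends}\label{sec:asymptotics}

We return to an annular end $E$ with its tame parametrization $X$. By Propositions~\ref{prop:tame}(c) and~\ref{prop:classification}, all limits of translates of $E$ are unduloids. It remains to show that their parameters and their position do not drift.

The bounded holomorphic function $q=Q/\df z^2$ tends exponentially to a constant, which is negative by Proposition~\ref{prop:classification}. So $\int\sqrt{-q}\,\df z$ is again a tame cylindrical parameter on a subend, and we can assume that $Q=-\df z^2$. The system~\eqref{eqn:system} then holds on $E$, and the data $U:E\to\mathcal N$ are bounded with all their derivatives. Moreover $G\to0$ as $x\to\infty$.

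\subsection{Decay of the Jacobi function}

\begin{proposition}\label{prop:decay}
There is $\delta>0$ such that $G$ and all its derivatives are $O(e^{-\delta x})$.
\end{proposition}

\begin{proof}
By elliptic estimates, it suffices to bound $G$. We will use the following observation. Let $d(x)\geq0$ be continuous and tend to zero, but not exponentially. Then there are $x_n\to\infty$ such that $d_n=d(x_n)>0$ and
\begin{equation}\label{eqn:slow}
d(x)\leq e^{|x-x_n|/n}d_n\qquad\text{for all }x\geq0.
\end{equation}
Indeed, choose $a_n$ such that $e^{a_n/n}d(a_n)>\max_{[0,n]}e^{x/n}d(x)$, and let $x_n$ maximize $e^{\min\{x,a_n\}/n}d(x)$. Passing to a subsequence, the translates of $E$ at $x_n$ converge to an unduloid $\Sigma$. The invariant $I$ of the curves $x=\mathrm{const}$ is the same for $E$ and for all its limits. By Lemma~\ref{lem:flux}, there are two cases.

\textbf{Case 1: $I>0$.} No limit is rotational. Each limit lies at bounded distance from $P=\{r=0\}$, so its plane of symmetry is $P$. Let $\refl$ be the reflection in $P$. Far out, $\refl(E)$ is therefore the normal graph over $E$ of a function $\psi$ that tends to zero with all its derivatives. Define $\iota$ by $\refl(X(\iota(p)))=\exp_{X(p)}(\psi(p)N(p))$. Along any convergent sequence of translates, $\iota$ converges to the mirror symmetry of the limit.

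Since $\refl$ is an involution, $\psi\circ\iota=-(1+o(1))\psi$. Where $Q\neq0$, the function $G$ depends smoothly on the $3$-jet of the surface, once the sense of $\partial_y$ is chosen, and it changes sign with that choice. Thus $|G+G\circ\iota|$ is bounded by a constant times the norm of the $3$-jet of $\psi$.

Assume that $d(x)=\max_y(|\psi|+|G|)$ does not decay exponentially, and take $x_n$ as above. Both $E$ and $\refl(E)$ are $H$-surfaces, so $\psi$ solves a linear elliptic equation whose coefficients converge to those of the Jacobi operator of $\Sigma$. By~\eqref{eqn:slow}, the translates of $\psi/d_n$ and $G/d_n$ subconverge smoothly to bounded Jacobi functions on $\Sigma$, not both zero. The first limit is odd, so it vanishes by Lemma~\ref{lem:liouville}. Then the second limit is odd as well, and it also vanishes. This is a contradiction.

\textbf{Case 2: $I=0$.} All limits are rotational, so $b\to0$. Assume that $d(x)=\max_y(|b|+|G|)$ does not decay exponentially, and take $x_n$ as above. From~\eqref{eqn:system} we obtain
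\[b_x=uG,\qquad b_{yy}=-(|\chi|^2+\eps^2|\zeta|^2)b+\alpha\nu G-uG_x,\qquad\int_0^\ell\beta G\,\df y=0.\]
So $b_y=O(d_n)$ near $x_n$. The translates of $G/d_n$ and $b/d_n$ subconverge to bounded functions $G_\infty$ and $b_\infty$ on $\Sigma$, where $G_\infty$ is a Jacobi function and $\partial_xb_\infty=uG_\infty$. On $\Sigma$ the data depend only on $x$, and $u$ has no zeros because $c_2u=\beta$.

Lemma~\ref{lem:liouville} applies to every vertical plane through the axis of $\Sigma$, that is, to every reflection $y\mapsto2y_0-y$. The odd part of $G_\infty$ for this reflection is a multiple of some $J_\Lambda$, which is periodic in $x$ and has no zeros for $y_0<y<y_0+\frac\ell2$. If the multiple were non-zero, the odd part of $b_\infty$ would be unbounded. So $G_\infty$ is even about every $y_0$, and depends only on $x$. The integral identity above now gives $G_\infty=0$.

Take $y_n$ at which $d(x_n)$ is attained, so that $|b(x_n,y_n)|/d_n\to1$. Let $\Sigma_n$ be the unduloid with the same data $U$, position and frame as $E$ at $(x_n,y_n)$. By~\eqref{eqn:integrals}, its parameter $|c_1|$ is comparable to $d_n$. Along $x=x_n$, the data and the frame of $E$ satisfy the same ordinary differential equations in $y$ as those of $\Sigma_n$, up to terms $O(|G|+|G_x|)=o(d_n)$. So the two curves, with their data and frames, differ by $o(d_n)$ for $|y-y_n|\leq2\ell$. The period $\ell_n$ of $\Sigma_n$ tends to $\ell$. As both curves are closed, it follows that $\ell_n=\ell+o(d_n)$.

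With base point $\Pi(X(x_n,y_n))$, the fluxes of $Y_0,Y_1,Y_2$ on $E$ and on $\Sigma_n$ therefore differ by $o(d_n)$. By Lemma~\ref{lem:flux}, those of $\Sigma_n$ are $O(d_n)$, and the invariant $I$ of $\Sigma_n$ is at least $d_n^2/C$. Hence the invariant of $E$ is at least $d_n^2/C-o(d_n^2)>0$, a contradiction.
\end{proof}

\subsection{Convergence to an unduloid}

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
We first find the limit of the data. Let $\Psi_x$ be the $x$-flow of~\eqref{eqn:flows}. By Lemma~\ref{lem:pendulum}, $\Psi_x(U)=\Psi_{x-j\omega(U)}(U)$ for all $j\in\Z$. So $\|\df\Psi_x\|\leq C(1+|x|)$ on each compact invariant set $\{|\chi|^2+\eps^2b^2\leq\mathrm{const}\}$. By Proposition~\ref{prop:decay}, $U(x,0)$ solves the equation of this flow up to an error $O(e^{-\delta x})$. Hence the path $x'\mapsto\Psi_{x-x'}(U(x',0))$, $x'\geq x$, has length $O(e^{-\delta x})$. It follows that $U_0=\lim_{x\to\infty}\Psi_{-x}(U(x,0))$ exists and
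\[U(x,0)=\Psi_x(U_0)+O(e^{-\delta x}).\]
Let $X_0$ be an unduloid with data $U_0$ at the origin.

Next we position $X_0$. Along $y=0$, its vector $(u,b,\nu)$ stays in a level set of $b$ in the unit sphere. Choose a smooth unit vector field tangent to the sphere near this set, and read its values as coordinates in the frame $\{e_1,e_2,N\}$. For large $x$, this defines horizontal unit vectors along $X(x,0)$ and along $X_0(x,0)$. The group $\mathrm{PSL}_2(\R)\times\R$ acts simply transitively on horizontal unit vectors, so we get two curves $\gamma$ and $\gamma_0$ in this group. Their logarithmic derivatives $A=\gamma^{-1}\gamma'$ and $A_0=\gamma_0^{-1}\gamma_0'$ are given by the same smooth function of $U$ and $G$. Thus $A_0$ is periodic and $A-A_0=O(e^{-\delta x})$.

For small $k$, the curve $\gamma_0\exp k$ has logarithmic derivative $A$ if and only if
\[k'=[k,A_0]+e(x,k),\]
where $e$ and $\partial_ke$ are $O(e^{-\delta x})$. Choose $\delta'\in(0,\delta)$ such that no Floquet exponent of the linear part has real part $-\delta'$. Then $k\mapsto k'-[k,A_0]$ has a right inverse on $e^{-\delta'x}L^\infty([x_0,\infty))$, with norm bounded independently of $x_0$. For large $x_0$, the contraction principle gives a solution $k=O(e^{-\delta'x})$. Two curves with the same logarithmic derivative differ by a left translation. So, after moving $X_0$ by an isometry, $\gamma=\gamma_0\exp k$.

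Now $X$ and $X_0$, together with their frames and data, differ by $O(e^{-\delta'x})$ along $y=0$. Integrating the equations in $y$ and using Proposition~\ref{prop:decay}, we get the same estimate for $|y|\leq2\ell$. The period of $X_0$ in $y$ is $\ell$, because $X_0$ is congruent to the limits of $E$. Finally, $X_0$ is embedded and periodic, so it has a tubular neighbourhood of constant width. Hence a subend of $E$ is the normal graph over an end of $X_0$ of a function that is $O(e^{-\delta'x})$. Elliptic estimates give the same decay for its derivatives.
\end{proof}

\end{document}
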